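\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Local statistics of tensor products]{Local Statistics of Tensor Products of Representations of the Classical Lie Groups}
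\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decompose the tensor product of two large representations of $U(N)$, $SO(2N+1)$, $Sp(2N)$ or $SO(2N)$, and choose a highest weight with probability proportional to the dimension of its isotypic component. We prove that, around all but $o(N)$ sites, the resulting particle configuration converges to the discrete sine process. The factors are only required to have limit shapes, outside of explicit degenerate cases. The same result holds for restrictions from unitary groups to orthogonal and symplectic groups. The proof uses no formula for the multiplicities. It rests on a reversible Markov dynamics that is hidden in every tensor product.
\end{abstract}

\keywords{Littlewood--Richardson coefficients, discrete sine process, bulk universality, free convolution, quantum ergodicity}

\maketitle
\setcounter{tocdepth}{1}
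\tableofcontents

\section{Introduction}

The decomposition of a representation of a classical group into irreducibles defines a random signature, which can be drawn as a configuration of particles on a lattice. For some distinguished representations this point process is determinantal, and it can then be studied down to the scale of single particles. Examples are the Plancherel measures of $O(\infty)$ \cite{BK} and the $z$-measures of type BC \cite{Cu2}. The bulk limit that one meets in solvable models of this kind is the discrete sine process, as for the Plancherel measures of symmetric groups \cite{BOO}.

The most basic decomposition problem, that of a tensor product, is not solvable in this sense. The multiplicities are the Littlewood--Richardson coefficients and their analogues of types $B,C,D$, and no determinantal structure is known for general factors. The global behavior is nevertheless well understood. After the work of Biane \cite{Bi1}, Bufetov and Gorin found the limit shape in all four series \cite{BG1} and the Gaussian fluctuations for $U(N)$ \cite{BG2}.

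Much less is known on the scale of the lattice. Gorin \cite{Go} proved bulk universality for the lower rows of the Gelfand--Tsetlin pattern attached to a tensor product. His argument uses the Gibbs property, which is not available for the top row, that is, for the highest weight itself. Gorin and Petrov \cite{GP} treated noncolliding random walks, which correspond to repeated tensoring with special representations. Ahn \cite{Ah} obtained the Airy process at the edge when there are sufficiently many factors. For sums of two random matrices, which are the semiclassical version of the problem, bulk universality is due to Che and Landon \cite{CL}. To our knowledge, the bulk statistics of the highest weight in a general tensor product have not been determined for any series of classical groups. We determine them here for all four series.

Our starting point is the Markov dynamics on signatures built by Borodin and Olshanski \cite{BO} in type $A$, and by Cuenca \cite{Cu1} in types $B,C,D$. In these chains a particle jumps at a rate equal to a ratio of Weyl dimensions times a function of its position, and the $zw$- or $z$-measure satisfies detailed balance. We show that every tensor product satisfies an approximate relation of the same form, and that such a relation forces the sine process.

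\subsection{Signatures and particle configurations}

Let $G=G_N$ be $U(N)$, $SO(2N+1)$, $Sp(2N)$ or $SO(2N)$. We call these types $A,B,C,D$. Let $V$ be the defining representation and $n=\dim V$. To the irreducible representation $V_\nu$ with highest weight $\nu\in\Z^N$ we attach the vector $\ell$ with coordinates
\begin{equation*}
\ell_i=\nu_i+N-i+\epsilon,\qquad \epsilon=\tfrac{1-N}{2},\ \tfrac12,\ 1,\ 0\quad\text{in types }A,B,C,D.
\end{equation*}
The particle configuration $\cL(\nu)$ is the set $\{\ell_i\}$ in type $A$, and the symmetric set $\{\pm\ell_i\}$ otherwise. It lies in a lattice $\LL$, which is $\Z$ or $\Z+\frac12$. A finite-dimensional unitary representation $\cV$ of $G$ defines the probability measure
\begin{equation}\label{eq:P}
P(\nu)=\frac{[\cV:V_\nu]\cdot\dim V_\nu}{\dim\cV},
\end{equation}
where $[\cV:V_\nu]$ is the multiplicity. We write $\cL$ for the corresponding random configuration.

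\subsection{Limit shapes}

A sequence of representations $\cV_N$ of $G_N$ has \emph{limit shape} $m$ if all highest weights that occur satisfy $|\nu_i|\leq const\cdot N$, and $\frac1n\sum_{x\in\cL}\delta_{x/n}$ converges weakly to $m$, in probability. Then $m$ is a compactly supported probability measure with density at most $1$. For irreducible representations this is a deterministic condition on the highest weights.

We set $k(m)=k$ if the density of $m$ is the indicator function of a union of $k$ disjoint closed intervals, and $k(m)=\infty$ if it has no such form. The trivial representation has $k(m)=1$, and large rectangular highest weights give $k(m)=2$.

Write $g_m(z)=\int(z-u)^{-1}m(du)$. The equations
\begin{equation}\label{eq:pm}
1+g_{m^+}=\exp(g_m),\qquad 1-g_{m^-}=\exp(-g_m)
\end{equation}
define probability measures $m^+$ and $m^-$, see Lemma \ref{lem:PP}. The \emph{quantized free convolution} $m_1\otimes m_2$ of \cite{BG1} is given, in our centering, by
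\begin{equation*}
(m_1\otimes m_2)^+=m_1^+\boxplus m_2^+\boxplus\delta_{-1/2},
\end{equation*}
where $\boxplus$ is the free additive convolution.

\subsection{The main theorem}

The discrete sine process of density $r\in[0,1]$ contains a finite set $F\subset\Z$ with probability
\begin{equation*}
\cS_r(F)=\det[S_r(x-x')]_{x,x'\in F},\qquad S_r(x)=\frac{\sin(\pi rx)}{\pi x},\quad S_r(0)=r.
\end{equation*}
Let $[t]$ be the largest point of $\LL$ that does not exceed $t$.

\begin{thm}\label{thm:main}
Consider one of the following two situations.
\begin{enumerate}
\item[(T)] $\cV=\cV'\otimes\cV''$, where $\cV',\cV''$ are representations of $G_N$ with limit shapes $m_1,m_2$, and $k(m_1),k(m_2)\geq2$. In types $B,C,D$, assume also that $k(m_1)$ and $k(m_2)$ are not both equal to $2$.
\item[(R)] $G_N$ is of type $B$, $C$ or $D$, and $\cV$ is the restriction to $G_N$ of a representation of $U(n)$ with limit shape $m_1$, where $k(m_1)\geq3$. Let $m_2$ be the reflection of $m_1$ in the origin.
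\end{enumerate}
Then $\cV$ has the limit shape $m=m_1\otimes m_2$. If $\rho$ is its density, then for every finite nonempty $F\subset\Z$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\int_\R\Big|P\big([nu]+F\subset\cL\big)-\cS_{\rho(u)}(F)\Big|\,du=0.
\end{equation}
\end{thm}

The new statement is \eqref{eq:main}. The absolute value is inside the integral, so the convergence holds at individual sites, with $o(N)$ exceptions. Nothing is assumed about the local structure of the factors, or about the regularity of $m_1$ and $m_2$. The factors may be reducible, so products of any fixed number of representations are covered as well. The liquid region $\{0<\rho<1\}$ always has positive measure. This follows from \eqref{eq:dens} below, because the free convolution of two measures that are not point masses has a nonzero absolutely continuous part \cite[Thm.~4.1]{Be}.

The theorem also describes a single typical highest weight.

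\begin{cor}\label{cor:lln}
In the setting of Theorem \ref{thm:main}, $\frac1n\#\{x: x+F\subset\cL\}$ converges in probability to $\int\cS_{\rho(u)}(F)\,du$. For example, in type $A$ the number of distinct values among $\nu_1,\dots,\nu_N$, divided by $N$, converges in probability to
\begin{equation*}
\int\Big(\rho(1-\rho)+\frac{\sin^2(\pi\rho)}{\pi^2}\Big)du.
\end{equation*}
\end{cor}

\begin{rem}
Neither condition on $k$ in (T) can be dropped. If $\cV'$ is irreducible and $\cV''$ is trivial, then $\cL$ is deterministic. If $G=Sp(2N)$ and both factors have highest weight $(N,\dots,N)$, then $k(m_1)=k(m_2)=2$, and only signatures with all parts even occur \cite{Ok}. The pattern ``particle, hole, particle'' then never appears on the positive half-line, so \eqref{eq:main} fails.
\end{rem}

\begin{rem}
We do not prove convergence at every prescribed site. The method also gives no information about the edges, or about the wall at the origin.
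\end{rem}

\subsection{The Markov dynamics behind the proof}

Let the Lie algebra act on the first factor of $\cV'\otimes\cV''$ only. This action connects the isotypic component $\nu$ to components $\nu'$ in which one particle has moved to the right and another to the left. The squared norms of these blocks are symmetric in $\nu,\nu'$, so they define a Markov chain that is reversible for \eqref{eq:P}.

We cannot compute the rates of this chain. We can, however, view the same operator as a matrix acting on $V\otimes\cV$, or as its transpose acting on $V^*\otimes\cV$. In the first picture, a quantum ergodicity argument shows that the total rate at which a given particle jumps to the right is asymptotically a ratio of Weyl dimensions times a smooth function. The second picture does the same for jumps to the left. Comparing the two pictures, we find that the fermionic wave function obtained as the square root of the law of $\cL$ in a window has asymptotically the lowest kinetic energy allowed by its density. It is therefore close to the Fermi sea, whose particles form the sine process.

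Several ingredients are borrowed. The invariant matrices go back to Perelomov and Popov \cite{PP}, and their use in this problem to \cite{Bi1,BG1}. Their asymptotic freeness for tensor products of $U(N)$ is a theorem of Collins, Novak and \'Sniady \cite{CNS}, and the random matrix analogue of case (R) is in \cite{MP}. Deducing quantum ergodicity from a macroscopic limit is Shnirelman's idea \cite{Sh}; see \cite{AL} for a version on graphs. Identifying a local equilibrium from a bound on a Dirichlet form is in the spirit of \cite{GPV}.

\subsection{Conventions}
\begin{enumerate}
\item The dependence on $N$ is usually omitted, and $o(1)$ refers to $N\to\infty$. We write $const$ for positive constants independent of $N$.
\item The normalized trace on any matrix algebra is $\tau$, and $\|Y\|_2^2=\tau(Y^*Y)$. The operator norm is $\|Y\|$.
\item Operators on $V$ or on $\cV$ are identified with the operators that they induce on $V\otimes\cV$. The normalized partial trace over $V$, or over $V^*$, is $\tr$. It takes values in $\End\cV$.
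\item A \emph{bond} is a point $y\in\LL+\frac12$. It joins the sites $y-\frac12$ and $y+\frac12$.
\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:fermi} gives a general criterion for a point process to be close to the sine process. Section \ref{sec:PP} introduces the invariant matrices. Sections \ref{sec:free} and \ref{sec:qe} prove their asymptotic freeness and quantum ergodicity. Section \ref{sec:balance} derives the balance relation and uses it to verify the criterion. The proofs of the main results are completed in Section \ref{sec:proof}. Appendix \ref{app} contains a computation in free probability that is used in Section \ref{sec:qe}.

\section{Generalities on Hopping Amplitudes}\label{sec:fermi}

Let $I$ be an interval of $L\geq2$ consecutive sites, and let $P_I$ be a probability measure on the subsets $\eta\subset I$. Let $y$ be a bond with both sites in $I$. If $\eta$ contains $y-\frac12$ but not $y+\frac12$, let $\eta^y$ be obtained by moving that particle to $y+\frac12$. The \emph{hopping amplitude} of $y$ is
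\begin{equation*}
K_I(y)=\sum_\eta\sqrt{P_I(\eta)P_I(\eta^y)},
\end{equation*}
where the sum is over all such $\eta$. The next proposition says that the sine process maximizes the mean hopping amplitude at a given density, and that this property is stable.

\begin{prop}\label{prop:fermi}
For $r\in[0,1]$ put
\begin{equation}\label{eq:deficit}
\dd=\frac{2\sin\pi r}{\pi}-\frac2L\sum_yK_I(y)-2\cos(\pi r)\Big(r-\frac{\E|\eta|}{L}\Big).
\end{equation}
Then $\dd\geq0$. For every finite nonempty $F\subset\Z$ there is a constant $c_F$, depending only on $F$, such that
\begin{equation*}
\frac1L\sum_{x:\ x+F\subset I}\big|P_I(x+F\subset\eta)-\cS_r(F)\big|\leq c_F\Big(\dd^{1/6}+\sqrt{\tfrac{\log L}{L}}\Big).
\end{equation*}
\end{prop}

\begin{proof}
\textbf{Step 1.} In the fermionic Fock space over $\ell^2(\LL)$, take the unit vector $\psi=\sum_\eta\sqrt{P_I(\eta)}\,\delta_\eta$. Here $\delta_\eta$ is the exterior product of the $\delta_x$, $x\in\eta$, in increasing order. Let $a(f)$ be the annihilation operators and $a_x=a(\delta_x)$. Define the real symmetric matrix $\gamma(x,x')=\langle a_{x'}^*a_x\psi,\psi\rangle$. Then $\|a(f)\psi\|^2=\langle\gamma f,f\rangle$, so $0\leq\gamma\leq\mathbf 1_I$. A jump to a neighboring site produces no sign. Hence
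\begin{equation*}
\gamma(y-\tfrac12,y+\tfrac12)=K_I(y),\qquad \Tr\gamma=\E|\eta|.
\end{equation*}

The function $\varphi(t)=\frac1L\sum_{x,x'}\gamma(x,x')e^{it(x-x')}$ on $[-\pi,\pi]$ takes values in $[0,1]$. Let $\varphi_0$ be the indicator function of $[-\pi r,\pi r]$, and let $h(t)=2\cos t-2\cos\pi r$. The function $h$ is nonnegative where $\varphi_0=1$ and negative elsewhere. Therefore
\begin{equation*}
\dd=\int h\,(\varphi_0-\varphi)\frac{dt}{2\pi}=\int|h|\,|\varphi_0-\varphi|\frac{dt}{2\pi}\geq0.
\end{equation*}
The set $\{|h|<s\}$ has measure $O(\sqrt s)$, uniformly in $r$. Taking $s=\dd^{2/3}$, we obtain
\begin{equation}\label{eq:L1}
\int|\varphi_0-\varphi|\frac{dt}{2\pi}\leq const\cdot\dd^{1/3}.
\end{equation}

\textbf{Step 2.} Let $S$ be the orthogonal projection with matrix $S_r(x-x')$; its symbol is $\varphi_0$. Write $a_x=b_x+d_x^*$, where $b_x=a((1-S)\delta_x)$ and $d_x=a(S\delta_x)^*$. We have
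\begin{equation*}
\|b_x\psi\|^2=\big((1-S)\gamma(1-S)\big)(x,x),\qquad\|d_x\psi\|^2=\big(S(1-\gamma)S\big)(x,x).
\end{equation*}
Splitting $1-\gamma=(\mathbf 1_I-\gamma)+\mathbf 1_{I^c}$, we get
\begin{equation}\label{eq:bd}
\sum_{x\in I}\big(\|b_x\psi\|^2+\|d_x\psi\|^2\big)\leq\Tr\big((1-S)\gamma\big)+\Tr\big(S(\mathbf 1_I-\gamma)\big)+\sum_{x\in I,\,x'\notin I}S_r(x-x')^2.
\end{equation}
The two traces add up to $L$ times the left side of \eqref{eq:L1}. The last sum is $O(\log L)$.

The probability $P_I(x+F\subset\eta)$ is the expectation of $\prod_{x'\in x+F}a_{x'}^*a_{x'}$ in $\psi$. Expand this product, and use the anticommutation relations to move all $b^*,d^*$ to the left of all $b,d$. The scalar term is the expectation in the state annihilated by all $b$ and $d$. By Wick's theorem it equals $\cS_r(F)$. Each of the other terms ends with some $b_{x'}$ or $d_{x'}$, or begins with the adjoint of one. Their number and their coefficients are bounded in terms of $F$, and all the operators have norm at most $1$. Hence
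\begin{equation*}
\big|P_I(x+F\subset\eta)-\cS_r(F)\big|\leq const\sum_{x'\in x+F}\big(\|b_{x'}\psi\|+\|d_{x'}\psi\|\big).
\end{equation*}
Sum over $x$, and apply the Cauchy--Schwarz inequality, \eqref{eq:bd} and \eqref{eq:L1}.
\end{proof}

\section{Invariant Matrices and Transition Measures}\label{sec:PP}

\subsection{The matrices $C^\pm$}

Put $V^+=V$ and $V^-=V^*$. For $Y=\sum E_{ij}\otimes Y_{ij}\in\End(V\otimes\cV)$, let $Y^t=\sum E_{ji}\otimes Y_{ij}\in\End(V^*\otimes\cV)$ be the partial transpose. In types $B,C,D$, the invariant bilinear form identifies $V^*$ with $V$, and we write $Y^\top$ for $Y^t$ carried back to $V\otimes\cV$. Both operations preserve the norm $\|\cdot\|_2$, self-adjointness and $G$-equivariance.

Let $\{X_\alpha\}$ be an orthonormal basis of the Hermitian matrices in the complexified Lie algebra of $G$. We use the form $\Tr(XX')$ in type $A$ and $\frac12\Tr(XX')$ otherwise, so that the standard weights $e_i$ are orthonormal. Let $\theta=0$ in type $A$, $\theta=1$ in types $B,D$, and $\theta=-1$ in type $C$. A computation with matrix units gives
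\begin{equation}\label{eq:complete}
\sum_\alpha X_\alpha YX_\alpha=n\tr Y-\theta Y^\top,\qquad\text{and in particular}\quad\sum_\alpha X_\alpha^2=n-\theta.
\end{equation}
If $\pi$ is the action on $\cV$, define the Hermitian $G$-equivariant operators
\begin{equation*}
\Omega=\sum_\alpha X_\alpha\otimes\pi(X_\alpha),\qquad C^+=\frac1n\Big(\Omega+\frac{n-\theta}2\Big),\qquad C^-=\frac1n\Big(\Omega^t-\frac{n-\theta}2\Big).
\end{equation*}
Thus $C^\pm$ acts on $V^\pm\otimes\cV$.

Let $e$ range over the weights of $V$. These are the $e_i$ in type $A$, the $\pm e_i$ in the other types, and also $0$ in type $B$. The product $V^\pm\otimes V_\nu$ is a multiplicity-free sum of representations $V_{\nu\pm e}$. Put
\begin{equation*}
q^\pm(\nu,e)=\frac{\dim V_{\nu\pm e}}{\dim V_\nu}
\end{equation*}
if $V_{\nu\pm e}$ occurs, and $q^\pm(\nu,e)=0$ otherwise. Let $\Pi_\nu$ be the isotypic projections of $\cV$. Let $\Pi^\pm_{\nu,e}$ be the projection onto the component of type $\nu\pm e$ in $V^\pm\otimes\Pi_\nu\cV$. The Casimir operator acts on $V_\nu$ by $|\ell|^2$ plus a constant. Comparing the Casimir operators of $V^\pm$, $V_\nu$ and $V_{\nu\pm e}$, we find
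\begin{equation}\label{eq:eigen}
nC^\pm\,\Pi^\pm_{\nu,e}=y^\pm(\nu,e)\,\Pi^\pm_{\nu,e},\qquad y^\pm(\nu,e)=(\ell,e)\pm\tfrac12|e|^2,\qquad\tau(\Pi^\pm_{\nu,e})=\frac{P(\nu)\,q^\pm(\nu,e)}n.
\end{equation}
For $e\neq0$, passing from $\nu$ to $\nu\pm e$ moves the particle at $(\ell,e)$ one step to the right or left, across the bond $y^\pm(\nu,e)$. In types $B,C,D$, its mirror image moves too.

\subsection{Transition measures}

The \emph{transition measures} of $\nu$ are the probability measures
\begin{equation*}
\mu^\pm_\nu=\frac1n\sum_eq^\pm(\nu,e)\,\delta_{y^\pm(\nu,e)/n}.
\end{equation*}
By \eqref{eq:eigen} and Schur's lemma, $\tr f(C^\pm)$ acts on $\Pi_\nu\cV$ as the scalar $\int f\,d\mu_\nu^\pm$. The next lemma is known, see \cite{BG1}. We prove it in our normalization.

\begin{lem}\label{lem:PP}
Suppose that $|\nu_i|\leq const\cdot N$. If $\frac1n\sum_{x\in\cL(\nu)}\delta_{x/n}\to m$, then $\mu_\nu^\pm\to m^\pm$. Conversely, if $\mu^+_\nu$ converges, then so does the empirical measure. The support of $m^\pm$ has exactly $k(m)$ points. The density $\rho$ of $m$ and the densities $\rho^\pm$ of the absolutely continuous parts of $m^\pm$ satisfy
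\begin{equation}\label{eq:dens}
\rho^+\rho^-=\Big(\frac{\sin\pi\rho}{\pi}\Big)^2,\qquad\{\rho^+>0\}=\{\rho^->0\}=\{0<\rho<1\},\qquad\text{almost everywhere.}
\end{equation}
\end{lem}

\begin{proof}
For $x\in\cL(\nu)$ put $\tilde q^\pm_x=\prod_{x'\in\cL(\nu),\,x'\neq x}\frac{x\pm1-x'}{x-x'}\geq0$. Expanding in partial fractions,
\begin{equation*}
1\pm\sum_x\frac{\tilde q^\pm_x}{z-x}=\prod_x\frac{z\pm1-x}{z-x},\qquad\text{so that}\quad\sum_x\tilde q_x^\pm=|\cL(\nu)|=n+O(1).
\end{equation*}
Replacing $z$ by $nz$ shows that $\frac1n\sum\tilde q^\pm_x\delta_{x/n}$ converges to a probability measure $m^\pm$ that satisfies \eqref{eq:pm}.

Let $x=(\ell,e)$. By Weyl's dimension formula, $q^\pm(\nu,e)=\tilde q^\pm_x$ in type $A$. In the other types, $q^\pm(\nu,e)=\tilde q^\pm_x(1+O(1/|x|))$ for $|x|\geq2$. Hence any limit point of $\mu_\nu^\pm$ agrees with $m^\pm$ away from the origin. Both are probability measures, so they are equal. The converse follows by compactness, because $m^+$ determines $m$.

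For almost every $u$ we have $g_m(u+i0)=H(u)-i\pi\rho(u)$ with $H(u)$ real. Then \eqref{eq:pm} gives $\rho^\pm=\pi^{-1}e^{\pm H}\sin\pi\rho$, which proves \eqref{eq:dens}. If $\rho$ is the indicator function of disjoint intervals $[s_j,t_j]$, $1\le j\leq k$, then $\exp g_m=\prod_j\frac{z-s_j}{z-t_j}$, so each of $m^\pm$ consists of $k$ atoms. Conversely, if one of $m^\pm$ has finite support, then $\exp g_m$ is a real rational function, and $\rho$ is of this form.
\end{proof}

Consequently, a sequence of representations whose highest weights are $O(N)$ has a limit shape if and only if, for every polynomial $f$, the operator $\tr f(C^+)$ converges in $\|\cdot\|_2$ to a scalar. In that case $\tr f(C^\pm)\to\int f\,dm^\pm$.

\section{Asymptotic Freeness}\label{sec:free}

In both situations of Theorem \ref{thm:main}, the matrix $\Omega/n$ splits as a sum $A+B$ of two Hermitian $G$-equivariant operators.
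\begin{itemize}
\item In case (T), let $nA$ and $nB$ be the matrices $\Omega$ of $\cV'$ and $\cV''$, acting on $V\otimes\cV'\otimes\cV''$.
\item In case (R), let $nA$ be the matrix $\Omega$ of $\cV$ as a representation of $U(n)$, and let $B=-A^\top$. The Lie algebra of $G$ is cut out by $X^\top=-X$, and this gives $A+B=\Omega/n$.
\end{itemize}
Write $A^+=A$, $A^-=A^t$, and similarly for $B$. By \eqref{eq:eigen}, the four operators $A^\pm,B^\pm$ have bounded norms. By Lemma \ref{lem:PP}, for every polynomial $f$,
\begin{equation}\label{eq:base}
\tr f(A^\pm\pm\tfrac12)\to\int f\,dm_1^\pm,\qquad\tr f(B^\pm\pm\tfrac12)\to\int f\,dm_2^\pm\qquad\text{in }\|\cdot\|_2.
\end{equation}
Let $\ba^\pm,\bb^\pm$ be free self-adjoint elements of a tracial von Neumann algebra, whose trace we also call $\tau$, such that $\ba^\pm\pm\frac12$ has law $m_1^\pm$ and $\bb^\pm$ has law $m_2^\pm$. Put $\bc^\pm=\ba^\pm+\bb^\pm$.

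\begin{prop}\label{prop:free}
For every noncommutative polynomial $p$,
\begin{equation*}
\big\|\tr p(A^\pm,C^\pm)-\tau\big(p(\ba^\pm,\bc^\pm)\big)\big\|_2\to0.
\end{equation*}
In particular, $\cV$ has the limit shape $m=m_1\otimes m_2$, and $\bc^\pm$ has law $m^\pm$.
\end{prop}

\begin{proof}
We treat the upper sign. For the lower sign, in case (T) one repeats the argument with $V^*$ in place of $V$. In case (R), the pair $(A^t,B^t)$ is unitarily equivalent to $(-B,-A)$.

Call $f(A)$ or $f(B)$ a \emph{centered letter} if $f$ is a polynomial and the partial trace of the letter tends to $0$. Since $C^+=A+B+\frac12+O(1/n)$, it suffices to prove that $\|\tr Y\|_2\to0$ for every product $Y$ of centered letters that alternate between $A$ and $B$. We use induction on the number of letters. For one letter there is nothing to prove, and \eqref{eq:base} identifies the centering constants.

The roles of $A$ and $B$ are symmetric. In case (R), they are exchanged by composing $\pi$ with $X\mapsto-X^\top$. So we may assume that $Y=f(A)\,Y_0\,f'(A)$, where $Y_0$ begins and ends with a $B$-letter, and $f'$ may be $1$.

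\textbf{Step 1.} Write $A=\frac1n\sum_\alpha X_\alpha\otimes D_\alpha$. In case (T), $D_\alpha$ is the action of $X_\alpha$ on $\cV'$. In case (R), and in this proof only, $\{X_\alpha\}$ is the basis for $U(n)$ and $D_\alpha=\pi(X_\alpha)$. By equivariance, for any polynomial $h$,
\begin{equation}\label{eq:der}
[D_\alpha,h(A)]=[h(A),X_\alpha],\qquad[D_\alpha,h(B)]=\begin{cases}0&\text{in case (T)},\\ [X_\alpha^\top,h(B)]&\text{in case (R)}.\end{cases}
\end{equation}
Put $Z=(\tr Y)^*$. Then \eqref{eq:der} gives $\|[D_\alpha,Z]\|\leq const$. There are at most $n^2$ indices $\alpha$, the $X_\alpha$ are orthogonal, and $\tau(X_\alpha^2)\leq2/n$. Hence
\begin{equation*}
\|[A,Z]\|_2^2\leq\frac2{n^3}\sum_\alpha\|[D_\alpha,Z]\|_2^2=O(1/n).
\end{equation*}
With $Y_1=f'(A)f(A)Y_0$, it follows that $\|\tr Y\|_2^2=\tau(YZ)=\tau(Y_1Z)+o(1)$.

\textbf{Step 2.} Since $D_\alpha$ commutes with $X_\alpha$, we have $\tau(X_\alpha[D_\alpha,Y_1Z])=0$. Therefore
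\begin{equation*}
\frac1n\sum_\alpha\tau\big(X_\alpha[D_\alpha,Y_1]Z\big)=-\tau\big(Y_1[A,Z]\big)=o(1).
\end{equation*}
Expand the left side by \eqref{eq:der}, treating $f'(A)f(A)$ as one letter. Each $A$-letter gives two terms, one for each cut $Y_1=Y'Y''$ adjacent to that letter. By \eqref{eq:complete}, such a term equals
\begin{equation*}
\pm\frac1n\sum_\alpha\tau(X_\alpha Y'X_\alpha Y''Z)=\pm\tau(\tr Y'\cdot\tr Y''\cdot Z)+O(1/n).
\end{equation*}
In case (R) the $B$-letters also give terms. These are $O(1/n)$, because $\sum_\alpha X_\alpha Y'X_\alpha^\top=\pm Y'^\top$.

The cut with $Y'=1$ contributes $-\tau(Y_1Z)$. For every other cut, $Y''$ is a nonempty final segment of $Y_0$, so $\|\tr Y''\|_2\to0$ by induction. Hence $\tau(Y_1Z)\to0$, as required.

The highest weights in $\cV$ are $O(N)$, so the last claim follows from the end of Section \ref{sec:PP}.
\end{proof}

\section{Quantum Ergodicity}\label{sec:qe}

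\subsection{The limiting algebra}

For self-adjoint $Y$ and $\bc$ in a tracial von Neumann algebra, let $\w_Y$ be the positive symmetric measure on $\R^2$ defined by
\begin{equation*}
\int\chi(u)\chi'(v)\,\w_Y(du\,dv)=\tau\big(Y\chi(\bc)Y\chi'(\bc)\big).
\end{equation*}
The following statement is proved in Appendix \ref{app}.

\begin{prop}\label{prop:freesum}
Let $\ba,\bb$ be free, bounded, self-adjoint and not scalar. Let $\bc=\ba+\bb$, and let $p$ be the density of the absolutely continuous part of its law. There are an open set $U\subset\R$, containing almost every point of $\{p>0\}$, and a continuous function $\omega:U\to\{\im z>0\}$, with the following properties. The Cauchy transform of $\bc$ extends continuously to $U$ from above, and $p>0$ on $U$. Moreover, for a real polynomial $f$ and
\begin{equation*}
\langle f\rangle_u=\frac{\tau\big(f(\ba)\,|\omega(u)-\ba|^{-2}\big)}{\tau\big(|\omega(u)-\ba|^{-2}\big)},
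\end{equation*}
we have:
\begin{enumerate}
\item $\tau\big(f(\ba)\chi(\bc)\big)=\int\chi(u)\langle f\rangle_u\,p(u)\,du$ for all $\chi\in C_c(U)$.
\item The restriction of $\w_{f(\ba)}$ to $\{(u,u):u\in U\}$ is $\langle f\rangle_u^2\,p(u)\,du$.
\item If the spectrum of $\ba$ or of $\bb$ has at least three points, then $\w_\ba$ gives no mass to $\{(u,-u):\pm u\in U\}$.
\end{enumerate}
\end{prop}

By Lemma \ref{lem:PP} and the hypotheses on $k(m_j)$, the proposition applies to both pairs $(\ba^\pm,\bb^\pm)$, and its part (3) applies in types $B,C,D$. We obtain open sets $U^\pm$ and averages $\langle f\rangle_u^\pm$. The variance of $\ba^\pm$ with respect to these averages,
\begin{equation*}
\sigma^\pm(u)=\langle x^2\rangle^\pm_u-\big(\langle x\rangle_u^\pm\big)^2,
\end{equation*}
is continuous and strictly positive on $U^\pm$.

In type $A$ put $\Lambda=U^+\cap U^-$. In the other types, let $\Lambda$ consist of the $u\neq0$ such that both $u$ and $-u$ lie in $U^+\cap U^-$. In these types $\rho$ is even. So by \eqref{eq:dens}, $\Lambda$ is always an open set of full measure in $\{0<\rho<1\}$. By \eqref{eq:pm}, $\rho$ is continuous on $\Lambda$.

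Fix a compact interval $J\subset\Lambda$. For $\delta>0$, let $O_\delta$ be the open set of pairs $(u,v)$ such that $u$ is in the interior of $J$ and $|u-v|>\delta$. In types $B,C,D$ we also require $|u+v|>\delta$. By part (1), the first marginal of $\w_{\ba^\pm}$ on $J$ is $\langle x^2\rangle^\pm_u\rho^\pm du$. Subtracting the diagonal by part (2), and using part (3), we obtain
\begin{equation}\label{eq:far}
\lim_{\delta\to0}\int_{O_\delta}\chi(u)\,\w_{\ba^\pm}(du\,dv)=\int_J\chi\,\sigma^\pm\rho^\pm\,du,\qquad\chi\in C(J).
\end{equation}

\subsection{Finite $N$}

For a Hermitian operator $Y$ on $V^\pm\otimes\cV$, we define $\w_Y$ with respect to $C^\pm$. Explicitly, each block $\Pi^\pm_{\nu',e'}Y\Pi^\pm_{\nu,e}$ contributes its squared norm $\|\cdot\|_2^2$ at the point $\frac1n(y^\pm(\nu,e),y^\pm(\nu',e'))$. Let $Y=f(A^\pm)-\chi(C^\pm)$, with $f$ a real polynomial and $\chi$ real and continuous. Then, by Proposition \ref{prop:free}, $\w_Y$ converges weakly to $\w_{f(\ba^\pm)-\chi(\bc^\pm)}$.

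If $\Pi=\Pi^\pm_{\nu,e}\neq0$, let $v^\pm(\nu,e)$ be the variance of $A^\pm$ in the state $\tau(\Pi\,\cdot\,)/\tau(\Pi)$. We have $\|\Pi A^\pm\Pi\|_2^2\geq\tau(\Pi A^\pm)^2/\tau(\Pi)$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{eq:out}
\|(1-\Pi)A^\pm\Pi\|_2^2\leq\tau(\Pi)\,v^\pm(\nu,e).
\end{equation}

\begin{prop}\label{prop:qe}
Fix $\kappa>0$. Call $\Pi^\pm_{\nu,e}$ \emph{bad} if $u=y^\pm(\nu,e)/n$ lies in $J$ and $v^\pm(\nu,e)>(1+\kappa)\sigma^\pm(u)$. The sum of the traces of the bad projections tends to $0$.
\end{prop}

\begin{proof}
We omit the sign. Let $f(x)=x$ or $x^2$. Let $\chi$ be a continuous function on $\R$ that equals $\langle f\rangle_u$ on $J$, and put $Y=f(A)-\chi(C)$. Sum over the projections $\Pi=\Pi_{\nu,e}$ whose eigenvalue $u$ lies in $J$:
\begin{equation*}
\sum\tau(\Pi)\Big(\frac{\tau(\Pi f(A))}{\tau(\Pi)}-\langle f\rangle_u\Big)^2\leq\sum\|\Pi Y\Pi\|_2^2\leq\w_Y\big(\{(u,u):u\in J\}\big).
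\end{equation*}
The set on the right is closed. So the upper limit is at most its measure under $\w_{f(\ba)-\chi(\bc)}$. By parts (1) and (2) of Proposition \ref{prop:freesum}, that measure is
\begin{equation*}
\int_J\big(\langle f\rangle_u^2-2\chi(u)\langle f\rangle_u+\chi(u)^2\big)p(u)\,du=0.
\end{equation*}
Thus the first two moments of $A$ in these states converge in mean square to $\langle x\rangle_u$ and $\langle x^2\rangle_u$. They are uniformly bounded, and $\sigma$ is bounded below on $J$, so the claim follows.
\end{proof}

\section{The Balance Relation}\label{sec:balance}

We keep $J$ fixed and take $\delta>0$. In types $B,C,D$, we assume that $\delta$ is smaller than the distance from $J$ to $0$. The rank $N$ is assumed large.

\subsection{Transitions}

A \emph{transition} is a quadruple $(\nu,\nu',e,e')$ with the following properties. The weights $\nu,\nu'$ occur in $\cV$. The weights $e,e'$ of $V$ are orthogonal, $e\neq0$, and $\nu'=\nu+e-e'$. Finally, the numbers
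\begin{equation*}
y=y^+(\nu,e)=y^-(\nu',e),\qquad y'=y^+(\nu',e')=y^-(\nu,e')
\end{equation*}
satisfy $(y/n,y'/n)\in O_\delta$. In a transition, one particle crosses the bond $y$ to the right. Up to mirror images, the only other change takes place at the distant point $y'$. We give each transition two weights:
\begin{equation*}
W^+=\big\|\Pi^+_{\nu',e'}\,A\,\Pi^+_{\nu,e}\big\|_2^2,\qquad W^-=\big\|\Pi^-_{\nu',e}\,A^t\,\Pi^-_{\nu,e'}\big\|_2^2.
\end{equation*}

By equivariance, a block of $A^\pm$ vanishes unless its two projections have the same $G$-type. This is the equation $\nu'=\nu+e-e'$. If $e'=\pm e$, the two eigenvalues of $nC^\pm$ satisfy $|y\mp y'|\leq1$, which is impossible in $O_\delta$. Also $e\neq0$ in $O_\delta$, because the zero weight occurs only in type $B$, where $0\notin J$. Hence
\begin{equation}\label{eq:total}
\sum_{\text{transitions}}\chi(y/n)\,W^\pm=\int_{O_\delta}\chi(u)\,\w_{A^\pm}(du\,dv).
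\end{equation}

\begin{lem}\label{lem:balance}
We have $\sum|W^+-W^-|=O(1/n)$, where the sum is over all transitions. Moreover, uniformly over the transitions with $W^+,W^->0$,
\begin{equation}\label{eq:cross}
q^+(\nu,e)\,q^-(\nu',e)=1+o(1).
\end{equation}
\end{lem}

\begin{proof}
Fix a transition and put $Y=\Pi_{\nu'}A\Pi_\nu$, so that $Y^t=\Pi_{\nu'}A^t\Pi_\nu$. Let $Y^+=Y\Pi^+_{\nu,e}$ and $Y^-=\Pi^-_{\nu',e}Y^t$. Then $W^\pm=\|Y^\pm\|_2^2$.

In type $A$, $\nu'-\nu$ is a difference of two weights of $V$ in only one way. Thus $Y^+=Y$ and $Y^-=Y^t$, and $W^+=W^-$.

In the other types there is exactly one more way, $\nu'-\nu=(-e')-(-e)$. We have $y^+(\nu,-e')=y^-(\nu',-e')=-y'$, and therefore
\begin{equation}\label{eq:channels}
Y(nC^++y')=(y+y')Y^+,\qquad(nC^-+y')Y^t=(y+y')Y^-.
\end{equation}
On the other hand, equivariance means $[Y,\pi(X_\alpha)]=[X_\alpha,Y]$. So
\begin{equation*}
Y\Omega-(\Omega^tY^t)^t=\sum_\alpha[Y,\pi(X_\alpha)]X_\alpha=\sum_\alpha X_\alpha YX_\alpha-(n-\theta)Y.
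\end{equation*}
The operator $\tr Y$ intertwines two different isotypic components, so it vanishes. By \eqref{eq:complete}, we get $Y\,nC^+-(nC^-Y^t)^t=-\theta Y^\top$. Together with \eqref{eq:channels}, this gives
\begin{equation*}
\|Y^+-(Y^-)^t\|_2=\frac{\|Y\|_2}{|y+y'|},\qquad\text{whence}\quad|W^+-W^-|\leq\frac{2\|Y\|_2^2}{\delta n}.
\end{equation*}
Each pair $(\nu,\nu')$ belongs to at most two transitions, and $\sum_{\nu,\nu'}\|Y\|_2^2=\|A\|_2^2$. This proves the first claim.

By Weyl's dimension formula, the left side of \eqref{eq:cross} is
\begin{equation*}
\prod_{\beta>0}\frac{(\ell+e,\beta)\,(\ell-e',\beta)}{(\ell,\beta)\,(\ell+e-e',\beta)},
\end{equation*}
where $\beta$ runs over the positive roots. A factor equals $1$ if $\beta$ is orthogonal to $e$ or to $e'$. The remaining roots are proportional to $e-e'$ or, in types $B,C,D$, to $e+e'$. For these, $|(\ell,\beta)|\geq\delta n-O(1)$, and \eqref{eq:cross} follows.
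\end{proof}

\subsection{A lower bound for the hopping amplitudes}

For an interval $I\subset\LL$, let $P_I$ be the law of $\cL\cap I$.

\begin{prop}\label{prop:hop}
For every $\kappa>0$ there is $\delta>0$ with the following property. For each bond $y\in nJ$, choose an interval $I(y)$ of at most $\delta n/2$ sites that contains $y\pm\frac12$. Then
\begin{equation*}
\liminf_{N\to\infty}\frac1n\sum_{y\in nJ}K_{I(y)}(y)\geq\frac1{1+\kappa}\int_J\frac{\sin\pi\rho}{\pi}\,du-\kappa.
\end{equation*}
\end{prop}

\begin{proof}
\textbf{Step 1.} Give a transition the weight $W=0$ if $\Pi^+_{\nu,e}$ or $\Pi^-_{\nu',e}$ is bad, and $W=\min(W^+,W^-)$ otherwise. The transitions that share a given projection $\Pi^+_{\nu,e}$ have total weight $W^+$ at most $\|A\|^2\tau(\Pi^+_{\nu,e})$, and similarly for $W^-$. So Proposition \ref{prop:qe} and Lemma \ref{lem:balance} give
\begin{equation}\label{eq:trim}
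\sum|W-W^+|=o(1),\qquad\sum|W-W^-|=o(1).
\end{equation}
Fix a bond $y\in nJ$ and put $u=y/n$. The weight $e$ is determined by $y$ and $\nu$, and also by $y$ and $\nu'$. Summing over the transitions through $y$, we obtain from \eqref{eq:out} and \eqref{eq:eigen}
\begin{equation}\label{eq:marg}
\sum_{\nu\text{ fixed}}\frac W{q^+(\nu,e)}\leq\frac{(1+\kappa)\,\sigma^+(u)}nP(\nu),\qquad\sum_{\nu'\text{ fixed}}\frac W{q^-(\nu',e)}\leq\frac{(1+\kappa)\,\sigma^-(u)}nP(\nu').
\end{equation}
Terms with $W=0$ are omitted from these sums.

\textbf{Step 2.} Let $I=I(y)$. Consider the transitions through $y$ with $W>0$ and $\cL(\nu)\cap I=\eta$. All other changes in the configuration take place outside $I$, so $\cL(\nu')\cap I=\eta^y$. By \eqref{eq:cross}, the Cauchy--Schwarz inequality and \eqref{eq:marg}, the total weight of these transitions satisfies
\begin{align*}
\sum W&\leq(1+o(1))\Big(\sum\frac W{q^+(\nu,e)}\Big)^{1/2}\Big(\sum\frac W{q^-(\nu',e)}\Big)^{1/2}\\
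&\leq(1+o(1))\,\frac{(1+\kappa)\sqrt{\sigma^+(u)\sigma^-(u)}}n\,\sqrt{P_I(\eta)P_I(\eta^y)}.
\end{align*}
Put $\chi=(\sigma^+\sigma^-)^{-1/2}$, and sum over $\eta$ and $y$. This gives
\begin{equation*}
\frac{1+\kappa}n\sum_{y\in nJ}K_{I(y)}(y)\geq(1-o(1))\sum_{\text{transitions}}\chi(y/n)\,W.
\end{equation*}

\textbf{Step 3.} We use \eqref{eq:trim}, \eqref{eq:total} and the weak convergence of $\w_{A^\pm}$. Since $O_\delta$ is open, the lower limit of the last sum is at least $\int_{O_\delta}\chi\,d\w_{\ba^\pm}$, for both signs. By \eqref{eq:far}, if $\delta$ is small, the mean of these two bounds is at least
\begin{equation*}
\frac12\int_J\Big(\rho^+\sqrt{\frac{\sigma^+}{\sigma^-}}+\rho^-\sqrt{\frac{\sigma^-}{\sigma^+}}\Big)du-\kappa\ \geq\ \int_J\sqrt{\rho^+\rho^-}\,du-\kappa.
\end{equation*}
By \eqref{eq:dens}, the last integrand is $\pi^{-1}\sin\pi\rho$.
\end{proof}

\section{Convergence to the Sine Process}\label{sec:proof}

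\begin{proof}[Proof of Theorem \ref{thm:main}]
The limit shape was found in Proposition \ref{prop:free}. The integrand in \eqref{eq:main} is at most $1$ and vanishes outside a fixed bounded set. It therefore suffices to treat separately the set $\{\rho\in\{0,1\}\}$ and an arbitrary compact interval $J\subset\Lambda$.

\textbf{Step 1.} For fixed $j\in\Z$, the functions $u\mapsto P([nu]+j\in\cL)$ take values in $[0,1]$, have uniformly bounded supports, and converge weakly to $\rho$. Hence they converge in $L^1$ to $0$ on $\{\rho=0\}$, and to $1$ on $\{\rho=1\}$. Since $\cS_0(F)=0$ and $\cS_1(F)=1$, these two sets contribute $o(1)$ to \eqref{eq:main}.

\textbf{Step 2.} Fix $J\subset\Lambda$ and $\kappa\in(0,1)$, and take $\delta$ from Proposition \ref{prop:hop}. Divide $J$ into finitely many intervals $J_j$ of length less than $\delta/3$, on each of which $\rho$ oscillates by at most $\kappa$. Let $r_j$ be a value of $\rho$ on $J_j$. Let $I_j$ be the set of sites within distance $\frac12$ of $nJ_j$, and $L_j=|I_j|$. Let $\dd_j\ge0$ be the quantity \eqref{eq:deficit} for $P_{I_j}$ and $r_j$.

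We have $L_j/n\to|J_j|$ and $\E|\cL\cap I_j|/n\to\int_{J_j}\rho$. Each bond in $nJ$ has both its sites in some $I_j$. So Proposition \ref{prop:hop} gives
\begin{equation*}
\limsup_{N\to\infty}\frac1n\sum_jL_j\dd_j\leq const\cdot\kappa,
\end{equation*}
with a constant independent of $\kappa$. By H\"older's inequality, the upper limit of $\frac1n\sum_jL_j\dd_j^{1/6}$ is at most $const\cdot\kappa^{1/6}$.

Now apply Proposition \ref{prop:fermi} to each $I_j$. The terms $\sqrt{\log L_j/L_j}$ tend to $0$, and the sites near the ends of the $I_j$ contribute $o(1)$. The function $r\mapsto\cS_r(F)$ is Lipschitz. Hence
\begin{equation*}
\limsup_{N\to\infty}\int_J\Big|P\big([nu]+F\subset\cL\big)-\cS_{\rho(u)}(F)\Big|\,du\leq const\cdot\kappa^{1/6}.
\end{equation*}
Letting $\kappa\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lln}]
Let $T_M(u)$ be the proportion of $j\in\{1,\dots,M\}$ for which $[nu]+j+F\subset\cL$. Then $\int T_M\,du=\frac1n\#\{x:x+F\subset\cL\}$. The first two moments of $T_M(u)$ are finite linear combinations of the probabilities in \eqref{eq:main}. So $\E\big(T_M(u)-\cS_{\rho(u)}(F)\big)^2$ converges in $L^1(du)$ to the variance of the same average under the sine process of density $\rho(u)$. Since $S_r(x)\to0$ as $x\to\infty$, uniformly in $r$, this variance tends to $0$ uniformly as $M\to\infty$. This proves the first claim. For the second, the number of distinct values among the $\nu_i$ is $\#\{x\in\cL:x+1\notin\cL\}$.
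\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:freesum}}\label{app}

\subsection{Subordination}

Let $R(z)=(z-\bc)^{-1}$ and $g(z)=\tau(R(z))$. We use the subordination theorem of Voiculescu and Biane \cite{Vo,Bi2}, in the form given in \cite{BB}. It provides analytic self-maps $\omega_1,\omega_2$ of the upper half-plane, with $\im\omega_j(z)\geq\im z$, such that
\begin{equation}\label{eq:sub}
g=\tau\big((\omega_1-\ba)^{-1}\big)=\tau\big((\omega_2-\bb)^{-1}\big),\qquad\omega_1+\omega_2=z+1/g.
\end{equation}
We extend them to the lower half-plane by conjugation. Define the elements
\begin{equation*}
\xi=g^{-1}(\omega_1-\ba)^{-1}-1,\qquad\zeta=g^{-1}(\omega_2-\bb)^{-1}-1,
\end{equation*}
which have trace zero. Taking imaginary parts in \eqref{eq:sub} gives $\im(1/g)=(1+\|\xi\|_2^2)\im\omega_1=(1+\|\zeta\|_2^2)\im\omega_2$. Hence
\begin{equation}\label{eq:im}
\|\xi\|_2^2\,\im\omega_1=\im(\omega_2-z),\qquad\|\zeta\|_2^2\,\im\omega_2=\im(\omega_1-z).
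\end{equation}
In particular $\|\xi\|_2\|\zeta\|_2<1$. Let primes indicate evaluation at a second point $z'\notin\R$. Then
\begin{equation*}
h(z,z')=\tau(\xi\xi')\,\tau(\zeta\zeta')\qquad\text{satisfies}\quad|h(z,z')|<1.
\end{equation*}

\begin{lem}\label{lem:two}
Let $f_1,f_2$ be polynomials in $\ba$, and let $\varpi=(1+\xi)(1+\xi')$. Then
\begin{equation}\label{eq:two}
\tau(f_1Rf_2R')=gg'\Big(\tau(f_1f_2\varpi)+\frac{\tau(\zeta\zeta')}{1-h(z,z')}\,\tau(f_1\varpi)\,\tau(f_2\varpi)\Big).
\end{equation}
\end{lem}

\begin{proof}
Both sides are analytic in $z$ and $z'$. So we may assume that $|\im z|$ and $|\im z'|$ are large, which makes $\xi,\zeta,\xi',\zeta'$ small in norm. By \eqref{eq:sub}, $g\,(z-\bc)=(1+\xi)^{-1}(1-\xi\zeta)(1+\zeta)^{-1}$. Thus $R/g$ is the sum of all alternating words in $\xi$ and $\zeta$, an expansion that we take from \cite{Ha}. Equivalently,
\begin{equation*}
R/g=(1+\xi)+(1+\xi)\,T\,(1+\xi),\qquad T=\sum_{j\geq0}\zeta(\xi\zeta)^j.
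\end{equation*}
Let $s_1,s_2$ be functions of $\ba$. Freeness gives $\tau(s_1T)=0$. It also gives $\tau(s_1Ts_2T')=0$ when $s_2$ has trace zero, and, by cyclicity, when $s_1$ has trace zero. Therefore
\begin{equation*}
\tau(s_1Ts_2T')=\tau(s_1)\,\tau(s_2)\,\tau(TT'),\qquad\tau(TT')=\sum_{j\geq0}\tau(\zeta\zeta')^{j+1}\tau(\xi\xi')^j.
\end{equation*}
Substituting the expansions of $R$ and $R'$ yields \eqref{eq:two}.
\end{proof}

\subsection{The set $U$}

For almost every $u\in\{p>0\}$, Fatou's theorem shows that $g,\omega_1,\omega_2$ have finite limits at $u+i0$, with $\im g=-\pi p(u)<0$. Then $\im\omega_1+\im\omega_2=\im(1/g)>0$. Since $\ba$ and $\bb$ are not scalar, \eqref{eq:im} shows that if one of $\im\omega_1,\im\omega_2$ is positive, so is the other. Hence both are positive.

The function $1-h(z,z)$ is bounded, analytic and nonzero in the upper half-plane. Its boundary values are therefore nonzero almost everywhere. Now write \eqref{eq:sub} as the system
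\begin{equation*}
\omega_2=z+\frac1{\tau((\omega_1-\ba)^{-1})}-\omega_1,\qquad\omega_1=z+\frac1{\tau((\omega_2-\bb)^{-1})}-\omega_2.
\end{equation*}
The derivatives of the right sides in $\omega_1$ and $\omega_2$ are $\tau(\xi^2)$ and $\tau(\zeta^2)$. So the Jacobian of the system is $\pm(1-h(z,z))$. By the implicit function theorem, $\omega_1$ and $\omega_2$ continue analytically across almost every point of $\{p>0\}$.

Let $U$ be the set of real points across which they continue, with $\im\omega_1,\im\omega_2>0$ and $h(z,z)\neq1$ at that point. Let $\omega=\omega_1|_U$. The set $U$ is open, $g$ extends continuously to it, and $\im g<0$ there.

\subsection{End of argument}

Let $z=u+is$ with $u\in U$ and $s\downarrow0$. All limits and bounds below are locally uniform in $u$.

Take $z'=\bar z$ in \eqref{eq:two}. Then $\varpi=|g|^{-2}|\omega_1-\ba|^{-2}$ has a bounded positive limit, and only the fraction in \eqref{eq:two} can be unbounded. The case $f_1=f_2=1$ determines its growth, because $s\,\tau(RR^*)=-\im g\to\pi p(u)$. Therefore
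\begin{equation}\label{eq:diag}
s\,\tau(f_1Rf_2R^*)\to\pi p(u)\,\langle f_1\rangle_u\langle f_2\rangle_u.
\end{equation}
For $f_2=1$ this proves part (1), since $\frac s\pi RR^*$ is the Poisson kernel evaluated at $\bc$.

For a continuous compactly supported $\chi$, we have
\begin{equation*}
\frac{2s}\pi\int\chi(u)\,\frac s{(u-v)^2+s^2}\cdot\frac s{(u-v')^2+s^2}\,du\to\chi(v)\,\mathbf 1_{\{v=v'\}}
\end{equation*}
pointwise and boundedly in $v,v'$. Hence, for self-adjoint $Y$,
\begin{equation}\label{eq:inv}
\int\chi(v)\,\mathbf 1_{\{v'=\pm v\}}\,\w_Y(dv\,dv')=\lim_{s\downarrow0}\frac{2s}\pi\int\chi(u)\,\tau\big(Y\im R(u+is)\,Y\im R(\pm u+is)\big)\,du.
\end{equation}

Take the upper sign, $Y=f(\ba)$ and $\chi\in C_c(U)$. The trace in \eqref{eq:inv} is the real part of $\frac12\big(\tau(YRYR^*)-\tau(YRYR)\big)$. The second term stays bounded by \eqref{eq:two}, because $h(z,z)\neq1$ on $U$. The first is given by \eqref{eq:diag}. This proves part (2).

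Finally, take the lower sign, $Y=\ba$ and $u\in U\cap(-U)$. By \eqref{eq:two}, the trace in \eqref{eq:inv} stays bounded near $u$ provided that neither $h(z,-z)$ nor $h(z,-\bar z)$ tends to $1$.

The function $1-h(z,-z)$ is analytic and nonzero in the upper half-plane, and it continues across $U\cap(-U)$. So its zeros there are isolated. They carry no mass, because by part (1) the marginal of $\w_\ba$ has no atoms in $U$.

For $z'=-\bar z$, suppose that the spectrum of $\ba$ has at least three points; the argument for $\bb$ is the same. The points $\overline{\omega_1(u)}$ and $\omega_1(-u)$ lie in opposite half-planes. A nontrivial linear combination of the functions $1$, $(\overline{\omega_1(u)}-x)^{-1}$ and $(\omega_1(-u)-x)^{-1}$ therefore has at most two real zeros. It follows that $\xi^*$ and $\xi'$ are not proportional in the limit, so $|\tau(\xi\xi')|<\|\xi\|_2\|\xi'\|_2$. Since $\|\xi\|_2\|\zeta\|_2\leq1$ and $\|\xi'\|_2\|\zeta'\|_2\leq1$, the limit of $|h(z,-\bar z)|$ is less than $1$.

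Thus the right side of \eqref{eq:inv} vanishes for every $\chi$ supported in $U\cap(-U)$ away from the isolated zeros. This proves part (3). \qed

\end{document}
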